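\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Transverse instability of charged black branes]{A criterion of transverse instability for black strings\\ and the Gubser--Mitra conjecture for charged branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the growing transverse modes of a static black string by means of a self-adjoint operator which increases with the wave number. We deduce the Gubser--Mitra conjecture for spherically symmetric perturbations of the charged black $p$-branes, including the D-branes, the M-branes and their standard intersections: the Gregory--Laflamme instability occurs if and only if the specific heat is negative.
\end{abstract}
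\maketitle

\section{Introduction}

This paper deals with the linearization of the system
\begin{equation}\label{ES}
\mathrm{Ric}(g)=d\phi\cdot d\phi+2V(\phi)\,g,\qquad \Box_g\phi=\nabla V(\phi).
\end{equation}
Here $g$ is a three-dimensional Lorentzian metric, $\phi$ takes values in a finite-dimensional Euclidean space $E$, and $V$ is smooth. We linearize about a black string, that is, a solution
\begin{equation}\label{string}
g=-e^{2\alpha(x)}dt^2+dx^2+e^{2\gamma(x)}dz^2,\qquad \phi=\phi(x),\qquad x>0,
\end{equation}
with a horizon at $x=0$. We want to count the perturbations proportional to $e^{\sigma t+ikz}$ with $\mathrm{Re}\,\sigma>0$ and $k\neq0$ real. The question comes from gravity in higher dimensions, where the spherically symmetric perturbations of a black brane obey a system of this type.

Gregory and Laflamme \cite{GL1,GL2} discovered numerically that neutral branes, and some charged ones, are unstable to long waves. Gubser and Mitra \cite{GM} conjectured that this instability is present exactly when the brane is locally thermodynamically unstable. The conjecture fails for some scalar couplings \cite{FGM}, so it has to be decided model by model. Its main test case is the family of charged $p$-branes of \cite{HS,DLP}, in which the specific heat can change sign as the charge grows.

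For this family, Reall \cite{Reall} gave a semiclassical argument relating static threshold modes to negative modes of the Euclidean action. The threshold modes were computed numerically in \cite{HKL,GO}, and formal long wave expansions support the conjecture as well \cite{Buchel,EHNO}. The analytic result closest to ours is due to Miyamoto \cite{Miy}, who excluded \emph{static} modes for magnetic strings without dilaton when the specific heat is positive. In the other direction, Hollands and Wald \cite{HW} showed that thermodynamically unstable vacuum branes carry perturbations of negative canonical energy; see \cite{Keir} for this method with charges and \cite{PW} for its relation to exponential growth. Collingbourne \cite{Col} constructed growing modes for the neutral string in dimension five. We know of no earlier proof of the equivalence for the charged family. We prove it for time-dependent spherically symmetric modes, in every dimension, for every dilaton coupling and with several charges (Theorem \ref{GMthm}).

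The strategy is taken from the work of Rousset and Tzvetkov \cite{RT} on solitary waves. They detect transverse instability from the static problem alone. If that problem is given by a self-adjoint operator $L(k)$ which increases with $k$, and if $L(0)$ has exactly one negative eigenvalue, then $L(k_0)$ has a simple kernel for some $k_0>0$, and a growing mode bifurcates from it. The spectrum of $L(0)$ is found by oscillation theory. We shall exhibit such a family $L(k)$ for \eqref{ES}. The implicit function argument of \cite{RT} does not apply as it stands, because the coefficient of $\sigma^2$ is singular at the horizon. We replace it by an identity between quadratic forms, which also gives the converse implication.

We make two assumptions on the solution \eqref{string}.
\begin{itemize}
\item[{\bf(H1)}] The functions $e^{\alpha}/x$, $\gamma$ and $\phi$ extend to even analytic functions near $x=0$, and $\kappa=\lim_{x\to0}e^\alpha/x$ is positive.
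\item[{\bf(H2)}] As $x\to+\infty$, we have $\alpha-\gamma\to0$, $x\gamma'\to\nu$ for some $\nu\in(1/2,1)$, $\phi'=O(x^{-1})$ and $|\phi''|+|\nabla^2V(\phi)|=O(x^{-2})$.
\end{itemize}
The first one describes a regular horizon with surface gravity $\kappa$. The second one is the form taken by asymptotic flatness after reduction to three dimensions.

Let $x_*$ be a primitive of $e^{-\alpha}$ and let $v=t+x_*$. In the coordinates $(v,x^2,z)$ the solution is smooth up to the future horizon $x^2=0$. By a \emph{mode} we mean a smooth complex solution
\[
(\delta g,\delta\phi)=e^{\sigma t+ikz}(h(x),u(x)),\qquad \mathrm{Re}\,\sigma>0,\quad k\in\mathbb R\setminus\{0\},
\]
of the linearization of \eqref{ES} which is smooth up to the future horizon, and such that $h$, $h'$ and $u$ grow at most polynomially at infinity. It is \emph{pure gauge} if it is the Lie derivative of $(g,\phi)$ along a vector field on $\{x>0\}$. Otherwise we call it a \emph{growing mode}. We denote by $\mathcal N(k)$ the sum over $\sigma$ of the dimensions of the spaces of modes modulo pure gauge.

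Set $w=e^{\alpha+\gamma}$ and
\begin{equation}\label{Lk}
L(k)\Phi=e^{2\gamma}\Big(-\frac1w(w\Phi')'+W\Phi\Big)+k^2\Phi,\qquad
W=\nabla^2V(\phi)+\frac2w\Big(\frac{w\,\phi'\otimes\phi'}{\alpha'}\Big)'.
\end{equation}
We will see that $\alpha'>0$ and that $e^{2\gamma}W$ is bounded. We realize $L(k)$ in $L^2(e^{\alpha-\gamma}dx;E)$ as the Friedrichs extension from $C_c^\infty(0,\infty)$. The criterion can now be stated.

\begin{theorem}\label{main}
Assume (H1) and (H2). For every $k\ne0$, $\mathcal N(k)$ is equal to the number of negative eigenvalues of $L(k)$, counted with multiplicity. Every growing mode has $\sigma$ real, and is gauge equivalent to a mode which decays faster than any power of $x$.
\end{theorem}

Since $L(k)=L(0)+k^2$, there is no growing mode if $L(0)\geq0$. If $L(0)$ has a single negative eigenvalue $-k_0^2$ and it is simple, which is the situation of \cite{RT}, then $\mathcal N(k)=1$ for $0<|k|<k_0$ and $\mathcal N(k)=0$ for $|k|\ge k_0$.

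Section 2 contains the proof of Theorem \ref{main}. In Section 3 we count the negative eigenvalues of $L(0)$ for the charged branes, and then write down the thresholds for the branes of string theory and M-theory.

\section{Proof of Theorem \ref{main}}

We first identify the growing modes with the bound states of a Schr\"odinger operator $M(k)$, whose dependence on $k$ is complicated. We then compare $M(k)$ with $L(k)$. The unknowns on which these two operators act are analogous to those used for neutral strings in \cite{HM} and \cite{KS} respectively; see also \cite{JRR} for master equations with one scalar field.

For the metric \eqref{string}, the system \eqref{ES} reads
\begin{equation}\label{bg}
(w\alpha')'=(w\gamma')'=-2wV,\qquad (w\phi')'=w\nabla V,\qquad \alpha'\gamma'=\tfrac12|\phi'|^2-V.
\end{equation}
Put $\theta=\alpha'+\gamma'$, $b=\alpha'-\gamma'$ and $m=\kappa e^{\gamma(0)}$. Then \eqref{bg} and (H1) give
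\begin{equation}\label{bg2}
bw=m,\qquad \gamma''-b\gamma'=\alpha''+b\alpha'=-|\phi'|^2 .
\end{equation}
Thus $\gamma'e^{\gamma-\alpha}$ is nonincreasing. It is positive for large $x$, so $\alpha'>\gamma'>0$ on $(0,\infty)$. By (H2), as $x\to\infty$,
\begin{equation}\label{asy}
e^\gamma=x^{\nu+o(1)},\qquad w=x^{2\nu+o(1)},\qquad \alpha'\sim\gamma'\sim\nu/x,\qquad x_*=x^{1-\nu+o(1)}.
\end{equation}

Fix $k\neq0$ and $\mathrm{Re}\,\sigma>0$, and set
\[
s=\sigma^2e^{-2\alpha},\qquad q=k^2e^{-2\gamma},\qquad A_0=\alpha'-\frac sb,\qquad C_0=\gamma'+\frac qb=\gamma'+\frac{k^2}{m}e^{\alpha-\gamma}.
\]
The function $C_0$ is positive on $(0,\infty)$ and tends to $k^2/m$ at infinity. Near $0$ it is odd and analytic, with $C_0'(0)>0$. For $(c,\beta)=(C_0,\gamma)$ or $(\alpha',\alpha)$, we define the symmetric matrix
\[
U[c,\beta]=\nabla^2V+\frac2c(\phi'\otimes\phi''+\phi''\otimes\phi')
+2\Big(1+\frac{\beta'}c+\frac{|\phi'|^2}{c^2}\Big)\phi'\otimes\phi'.
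\]
From \eqref{bg2} we get $C_0'=bC_0-|\phi'|^2$ and, in both cases,
\begin{equation}\label{wc}
\Big(\frac wc\Big)'=w\Big(\frac{2\beta'}c+\frac{|\phi'|^2}{c^2}\Big).
\end{equation}
In particular $U[\alpha',\alpha]=W$. We write $U=U[C_0,\gamma]$. Both $U$ and $W$ are even and analytic near $0$, and are $O(x^{-2})$ at infinity. Let
\[
M(k)=e^{2\alpha}\Big(-\frac1w\partial_x w\partial_x+q+U\Big)
=-e^{-\gamma}\partial_{x_*}e^{\gamma}\partial_{x_*}+e^{2\alpha}(q+U),
\]
acting in $L^2(\mathbb R,e^\gamma dx_*)$. Its potential is bounded, and tends to $0$ at $-\infty$ and to $k^2$ at $+\infty$. Hence $M(k)$ is essentially self-adjoint on $C_c^\infty$, with essential spectrum in $[0,\infty)$. Similarly $e^{2\gamma}W\to0$ at infinity, so the essential spectrum of $L(k)$ lies in $[k^2,\infty)$.

\begin{lemma}\label{red}
The space of modes with parameters $(\sigma,k)$, modulo pure gauge, is isomorphic to $\ker(M(k)+\sigma^2)$. Each class contains a mode which decays faster than any power of $x$.
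\end{lemma}

\begin{proof}
\emph{Step 1: choice of gauge.} Write
\[
h=-2Ae^{2\alpha}dt^2+2B\,dx^2+2Ce^{2\gamma}dz^2+2\sigma P\,dt\,dx+2ikQ\,dx\,dz+2ik\sigma R\,dt\,dz .
\]
The Lie derivative along $e^{\sigma t+ikz}(\sigma e^{-2\alpha}T\partial_t+X\partial_x-ike^{-2\gamma}Z\partial_z)$, where $T,X,Z$ are functions of $x$, has the components
\begin{gather*}
A=\alpha'X+sT,\qquad B=X',\qquad C=\gamma'X+qZ,\qquad u=X\phi',\\
P=X-T'+2\alpha'T,\qquad Q=X-Z'+2\gamma'Z,\qquad R=-T-Z.
\end{gather*}
For such a perturbation, the quantity $G=\frac12(P+Q-R')+\alpha'R$ equals $X-bZ$. Consequently
\begin{equation}\label{Psi}
\Psi=u-\frac{C+qG/b}{C_0}\,\phi'
\end{equation}
vanishes. The expression $ik\sigma C_0\Psi$ is polynomial in $\sigma$ and $ik$ when written in terms of $(h,u)$. Replacing these by $\partial_t$ and $\partial_z$, we obtain a differential operator which annihilates all Lie derivatives. So $\Psi=0$ for every pure gauge mode.

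Given any perturbation, solve $Z'-\theta Z=Q-G$ and take $X=bZ-G$, $T=R-Z$. Adding the corresponding Lie derivative makes $R$, $G$ and $Q$ vanish, and hence also $P$. We may therefore assume on $\{x>0\}$ that $h$ is diagonal. The choice $X=1$, $Z=-T=1/b$ defines a vector field $\xi_0$ whose Lie derivative is diagonal, with
\begin{equation}\label{gauge}
B=0,\qquad (A,C,u)=(A_0,C_0,\phi').
\end{equation}

\emph{Step 2: the equations.} For a metric $\sum\pm H_i^2dx_i^2$ in dimension three and distinct indices $i,j,l$, one has
\[
-H_l\,\mathrm{Ric}_{ij}=\partial_i\partial_jH_l-\partial_j(\log H_i)\,\partial_iH_l-\partial_i(\log H_j)\,\partial_jH_l .
\]
The linearized $tz$ equation is thus $ik\sigma B=0$, so that $B=0$. The $tx$ and $xz$ equations become
\begin{align}
C'-bC&=-\phi'\cdot u,\label{e1}\\
A'+bA&=-\phi'\cdot u.\label{e2}
\end{align}
By the Gauss equation for the surfaces $x=\mathrm{const}$, the $xx$ component of the equation for the Einstein tensor is
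\[
\alpha'C'+\gamma'A'-sC-qA=\phi'\cdot u'-\nabla V\cdot u .
\]
The scalar field equation is $u''+\theta u'-(s+q)u+(A+C)'\phi'=\nabla^2V\,u$. In view of \eqref{e1}, \eqref{e2} and \eqref{bg}, these two equations are equivalent to
\begin{align}
b(A_0C-C_0A)&=\phi'\cdot u'-\phi''\cdot u,\label{e3}\\
(\mathcal P+s)u&=b(C-A)\phi',\label{e4}
\end{align}
where
\[
\mathcal P=-\frac1w\partial_xw\partial_x+q+\nabla^2V+2\phi'\otimes\phi'.
\]
The remaining equations follow from these. Indeed, let $\mathcal E$ be the linearized difference between the Einstein tensor and the stress tensor. If \eqref{e1}--\eqref{e4} hold, then $\mathcal E$ is diagonal, and it is divergence free by the Bianchi identity and the scalar field equation. The $t$ and $z$ components of its divergence are $\sigma\mathcal E^t_t$ and $ik\mathcal E^z_z$. Hence $\mathcal E=0$.

\emph{Step 3: elimination.} The triple \eqref{gauge} solves \eqref{e1}--\eqref{e4}, as one also checks directly from \eqref{bg} and \eqref{bg2}. Write
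\begin{equation}\label{subst}
C=\chi C_0,\qquad A=\chi A_0+\tilde A,\qquad u=\Psi+\chi\phi',
\end{equation}
in agreement with \eqref{Psi}. Then \eqref{e1}, \eqref{e3} and \eqref{e4} become
\begin{gather}
C_0\chi'=-\phi'\cdot\Psi,\qquad -bC_0\tilde A=\phi'\cdot\Psi'-\phi''\cdot\Psi+|\phi'|^2\chi',\label{rec}\\
(\mathcal P+s)\Psi=2\chi'\phi''+(\chi''+\theta\chi'-b\tilde A)\phi'.\label{pre}
\end{gather}
Differentiating the first equation of \eqref{rec} and using the second one, we find
\[
\chi''+\theta\chi'-b\tilde A=2\gamma'\chi'+\frac{2}{C_0}\big(|\phi'|^2\chi'-\phi''\cdot\Psi\big).
\]
Hence, given \eqref{rec}, equation \eqref{pre} is equivalent to
\begin{equation}\label{master}
-\frac1w(w\Psi')'+(s+q+U)\Psi=0,
\end{equation}
which is the differential equation $(M(k)+\sigma^2)\Psi=0$. If $\Psi=0$, then $\chi$ is constant and $\tilde A=0$, so the perturbation is pure gauge.

Conversely, let $\Psi$ solve \eqref{master}, and define $(A,C,u)$ by \eqref{rec} and \eqref{subst}. Then \eqref{e1}, \eqref{e3} and \eqref{e4} hold. We multiply \eqref{e3} by $w/m$ and differentiate. Using \eqref{e1}, \eqref{e4} and the equations for \eqref{gauge}, we get
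\[
-|\phi'|^2(C-A)-A_0\,\phi'\cdot u-C_0(A'+bA)=-|\phi'|^2(C-A)+(C_0-A_0)\,\phi'\cdot u .
\]
Since $C_0>0$, this is \eqref{e2}.

\emph{Step 4: boundary conditions.} In the variable $x_*$, the coefficients of \eqref{master} converge at both ends. The limit equations are $\partial_{x_*}^2\Psi=\sigma^2\Psi$ at $-\infty$ and $\partial_{x_*}^2\Psi=(\sigma^2+k^2)\Psi$ at $+\infty$. Neither $\sigma^2$ nor $\sigma^2+k^2$ belongs to $(-\infty,0]$, so there is an exponential dichotomy at each end \cite{Cop}. This means that the solutions for which $(\Psi,\partial_{x_*}\Psi)$ decays exponentially at that end form a space of dimension $\dim E$, and that this pair grows exponentially for all other solutions.

Consider a mode in its original gauge. Smoothness at the future horizon implies that $u$, $C$, $R$, $xP$, $xQ$ and $xR'$ are bounded near $0$. So $\Psi$ is bounded there, by \eqref{Psi}. At infinity $\Psi$ grows at most polynomially in $x$, hence in $x_*$. By the equation, the same bounds hold for $\partial_{x_*}\Psi$. Therefore $\Psi$ decays exponentially at both ends, and $\Psi\in\ker(M(k)+\sigma^2)$.

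Now let $\Psi\neq0$ belong to this kernel. Then $\sigma^2$ is real, so $\sigma>0$. Let $\mathcal A$ be the class of products of $e^{\sigma x_*}$ with an even analytic function near $0$. The point $x=0$ is a regular singular point of \eqref{master} with exponents $\pm\sigma/\kappa$. The Frobenius solutions with exponent $\sigma/\kappa$ form a space of dimension $\dim E$, so $\Psi\in\mathcal A$. Choose $\chi(0)=0$ in \eqref{rec}. Then $\chi\in x\mathcal A$, $C\in x^2\mathcal A$ and $u,A\in\mathcal A$. Since $b\sim1/x$ and $\sigma/\kappa+1\ne0$, equation \eqref{e2} forces $A\in x^2\mathcal A$. The tensor
\[
x^2e^{2\alpha}dt^2=(xe^\alpha dv-x\,dx)^2
\]
is smooth in $(v,x^2)$. Thus the perturbation is smooth up to the future horizon.

At infinity, $\Psi$ and $\Psi'$ decay faster than any power of $x$, by \eqref{asy}. Hence $\chi$ has a limit $\chi_\infty$, and $(A,C,u)-\chi_\infty(A_0,C_0,\phi')$ decays in the same way, together with its derivative. We subtract the Lie derivative along $\chi_\infty\omega(x)\xi_0$, where $\omega$ is smooth, vanishes near $0$ and equals $1$ near infinity. The result is a rapidly decaying mode with the prescribed $\Psi$.
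\end{proof}

By Lemma \ref{red}, $\mathcal N(k)$ is the number of negative eigenvalues of $M(k)$. It remains to compare the quadratic forms of $M(k)$ and $L(k)$, which are
\begin{align*}
\mathcal M_k(\Psi)&=\int_0^\infty \mathfrak m(\Psi)\,w\,dx,& \mathfrak m(\Psi)&=|\Psi'|^2+q|\Psi|^2+U\Psi\cdot\Psi,\\
\mathcal L_k(\Phi)&=\int_0^\infty \mathfrak l(\Phi)\,w\,dx,& \mathfrak l(\Phi)&=|\Phi'|^2+q|\Phi|^2+W\Phi\cdot\Phi .
\end{align*}
The \emph{index} of a form is the largest dimension of a subspace on which it is negative definite. By the min-max principle, the numbers of negative eigenvalues are the indices on $C_c^\infty(0,\infty)$. Let $\mathcal D$ be the space of smooth $E$-valued functions with compact support in $[0,\infty)$. Since $w=O(x)$, a logarithmic cut-off near $0$ shows that the indices on $\mathcal D$ are the same.

We call $\Phi,\Psi\in\mathcal D$ \emph{associated} if there is a scalar function $\delta$, vanishing for large $x$, such that
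\begin{equation}\label{assoc}
\Phi=\Psi+\delta\phi',\qquad \delta'=\frac{\phi'\cdot\Phi}{\alpha'}-\frac{\phi'\cdot\Psi}{C_0}.
\end{equation}
When either $\Phi$ or $\Psi$ is given, this is a linear differential equation for $\delta$ with coefficients smooth on $[0,\infty)$. Association is therefore a linear bijection of $\mathcal D$.

\begin{lemma}\label{ident}
If $\Phi$ and $\Psi$ are associated, then
\[
\mathcal M_k(\Psi)=\mathcal L_k(\Phi)+m\,C_0'(0)\,\delta(0)^2 .
\]
\end{lemma}

\begin{proof}
Let $\psi=-\int_0^x\phi'\cdot\Phi/\alpha'$ and $\chi=\psi+\delta$. Then $\psi=O(x^3)$ near $0$, and
\[
\alpha'\psi'=-\phi'\cdot\Phi,\qquad C_0\chi'=-\phi'\cdot\Psi,\qquad u:=\Phi+\psi\phi'=\Psi+\chi\phi'.
\]
We compute in two ways the density $\mathfrak p(u)=|u'|^2+q|u|^2+\nabla^2Vu\cdot u+2(\phi'\cdot u)^2$ of the form of $\mathcal P$. Set $\Delta=C_0-\alpha'$. Then $\Delta'=b(C_0+\alpha')$, and \eqref{e4} applied to \eqref{gauge} gives $\mathcal P\phi'=b\Delta\phi'$. With $F=\phi'\cdot\Psi$, expanding the square therefore yields
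\begin{align*}
w\mathfrak p(u)={}&w\mathfrak p(\Psi)+w\big(2\chi'(F'-2\phi''\cdot\Psi)+\chi'^2|\phi'|^2\big)\\
&+m\Delta\big(2\chi F+\chi^2|\phi'|^2\big)+\big(w\chi\,\phi''\cdot(2\Psi+\chi\phi')\big)'.
\end{align*}
We substitute $\chi'=-F/C_0$. By \eqref{wc}, the first line of the right-hand side is $w\mathfrak m(\Psi)-(wF^2/C_0)'$. Moreover,
\[
\Delta\big(2\chi F+\chi^2|\phi'|^2\big)=2b(C_0\chi)^2-(\Delta C_0\chi^2)'.
\]
The same computation applies with $(\Phi,\psi,\alpha')$ in place of $(\Psi,\chi,C_0)$, using $\alpha''=-b\alpha'-|\phi'|^2$. With $C=C_0\chi$ and $A=\alpha'\psi$, we obtain
\[
w\mathfrak p(u)=w\mathfrak m(\Psi)+2mbC^2+\mathcal B[\Psi,\chi,C_0]'
=w\mathfrak l(\Phi)+2mbA^2+\mathcal B[\Phi,\psi,\alpha']',
\]
where
\[
\mathcal B[\Psi,\chi,c]=w\chi\,\phi''\cdot(2\Psi+\chi\phi')-\frac wc(\phi'\cdot\Psi)^2-m\Delta c\chi^2 .
\]
The functions $C$ and $A$ satisfy \eqref{e1} and \eqref{e2}, so that $2b(C^2-A^2)=((C-A)^2)'$. Hence
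\[
w\mathfrak l(\Phi)-w\mathfrak m(\Psi)=\big(\mathcal B[\Psi,\chi,C_0]-\mathcal B[\Phi,\psi,\alpha']+m(C-A)^2\big)'.
\]
For large $x$ we have $\Phi=\Psi=0$ and $\chi=\psi$, and the bracket equals $-m\Delta^2\chi^2+m\Delta^2\chi^2=0$. As $x\to0$, all its terms tend to zero except $-m\Delta C_0\chi^2$. Since $\Delta\sim-1/x$, this term tends to $mC_0'(0)\delta(0)^2$. Integration gives the lemma.
\end{proof}

Lemma \ref{ident} shows that the index of $\mathcal M_k$ is at most that of $\mathcal L_k$. For the opposite inequality, we remove the boundary term by a correction far from the horizon. This uses $k\ne0$ in an essential way. From \eqref{assoc},
\[
\big(C_0e^{\gamma-\alpha}\delta\big)'=e^{\gamma-\alpha}\Big(\frac{C_0}{\alpha'}-1\Big)\phi'\cdot\Phi ,
\]
and $C_0e^{\gamma-\alpha}$ has a positive limit at $0$. Thus $\delta(0)=0$ if and only if
\[
\Lambda(\Phi):=\int_0^\infty e^{\gamma-\alpha}\Big(\frac{C_0}{\alpha'}-1\Big)\phi'\cdot\Phi\,dx=0 .
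\]
Let $\Phi_j=\omega(x/j)\phi'$, where now $\omega\in C_c^\infty(0,\infty)$ is nonnegative and equals $1$ on $[1,2]$. By (H2) and \eqref{asy},
\[
\mathcal L_k(\Phi_j)=O\big(j^{2\nu-3+o(1)}+j^{-1}\big)\longrightarrow0 .
\]
On the other hand, $C_0/\alpha'\sim k^2x/(m\nu)$, and $|\phi'|^2\ge-\gamma''$ by \eqref{bg2}. So for some $c_1>0$ and all large $j$,
\[
\Lambda(\Phi_j)\geq c_1\,j\big(\gamma'(j)-\gamma'(2j)\big)\longrightarrow c_1\nu/2 .
\]
Let $\mathcal V\subset\mathcal D$ be a finite-dimensional space on which $\mathcal L_k$ is negative definite. For $j$ large, the support of $\Phi_j$ is disjoint from those of the elements of $\mathcal V$. The functions
\[
\Phi-\frac{\Lambda(\Phi)}{\Lambda(\Phi_j)}\,\Phi_j,\qquad\Phi\in\mathcal V,
\]
then form a space of the same dimension, on which $\Lambda=0$ and $\mathcal L_k$ is still negative definite. By Lemma \ref{ident}, $\mathcal M_k$ is negative definite on the associated space. The two indices are equal, and Theorem \ref{main} follows. \qed

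\section{Examples}

To apply Theorem \ref{main} we need the index of $\mathcal L_0$. We obtain it from solutions of the differential equation
\begin{equation}\label{jac}
-(w\Phi')'+wW\Phi=0 ,
\end{equation}
which are produced by varying the string at fixed surface gravity.

\begin{lemma}\label{family}
Let $(A,C,u)$ be the derivative of $(\alpha,\gamma,\phi)$, at fixed $x$, along a smooth family of solutions of \eqref{bg} which satisfy (H1) with the same $\kappa$. Then $\Phi=u-A\phi'/\alpha'$ is smooth on $[0,\infty)$ and solves \eqref{jac}.
\end{lemma}

\begin{proof}
Adding a constant to $\gamma$ preserves \eqref{bg}. We may thus assume that $\gamma(0)$, and hence $m$, is constant in the family. By \eqref{bg} we have $\gamma''+\gamma'^2+\frac12|\phi'|^2+V=0$, and the derivative of this relation along the family is
\[
\big(w(C'-bC+\phi'\cdot u)\big)'=0.
\]
Since $C(0)=w(0)=0$, equation \eqref{e1} holds. The derivative of $bw=m$ is $A'-C'+b(A+C)=0$, which gives \eqref{e2}. The last two equations of \eqref{bg} give \eqref{e3} and \eqref{e4} with $s=q=0$.

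The system \eqref{e1}--\eqref{e4} is invariant under the exchange of $(\alpha,A,s)$ and $(\gamma,C,q)$, which changes $b$ into $-b$. After this exchange, the elimination leading to \eqref{master} gives \eqref{jac}, because $U[\alpha',\alpha]=W$.
\end{proof}

We also need the following case of the classical Morse index theorem. We include the proof because the endpoint $x=0$ is singular.

\begin{lemma}\label{morse}
Let $Y(x)$ be a square matrix whose columns are $\dim E$ independent solutions of \eqref{jac}, smooth on $[0,\infty)$. If $Y(x)$ is invertible for all $x>0$, then $L(0)\ge0$. If $Y$ is singular at exactly one point $x_1>0$, with a kernel of dimension one, then $L(0)$ has exactly one negative eigenvalue, and it is simple.
\end{lemma}

\begin{proof}
A smooth solution satisfies $w\Phi'=\int_0^xwW\Phi$, so it is determined by $\Phi(0)$. Hence $Y(0)$ is invertible. The matrix $w(Y^TY'-Y'^TY)$ is constant, and therefore zero. Integration by parts then gives
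\[
\mathcal L_0(Y\zeta)=\int_0^\infty|Y\zeta'|^2w\,dx\geq 0
\]
for every smooth $\zeta$ with compact support in $[0,\infty)$. This settles the first case.

In the second case, let $e$ span $\ker Y(x_1)$. The vector $Y'(x_1)e$ is nonzero, and it is orthogonal to the range of $Y(x_1)$ since $Y^TY'=Y'^TY$. So $\det Y$ has a simple zero at $x_1$. By Cramer's rule, $Y^{-1}\Phi$ is smooth whenever $\Phi(x_1)$ lies in the range of $Y(x_1)$. Thus $\mathcal L_0\ge0$ on a hyperplane of $\mathcal D$. Finally, $\Phi_1=\mathbf 1_{[0,x_1]}Ye$ satisfies
\[
\mathcal L_0(\Phi_1+\tau\Xi)=2\tau\, w(x_1)\,Y'(x_1)e\cdot\Xi(x_1)+\tau^2\mathcal L_0(\Xi),\qquad\Xi\in\mathcal D .
\]
This is negative for suitable $\Xi$ and $\tau$, and remains so after smoothing. The index is therefore one.
\end{proof}

\subsection{Charged black branes}

Let $n\geq2$ and $p\geq1$. In dimension $n+p+2$ we consider a metric $\mathbf g$, a vector of dilatons $\varphi$ (possibly absent) and finitely many closed $n$-forms $F_i$, with Lagrangian
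\[
R(\mathbf g)-\frac12|d\varphi|^2-\frac1{2\,n!}\sum_ie^{a_i\cdot\varphi}F_i^2 .
\]
Put $\ell=n-1$ and $\varepsilon=1/(2(n+p))$. The couplings are assumed to satisfy the usual intersection rule
\begin{equation}\label{rule}
a_i\cdot a_j+4\varepsilon\ell(p+1)=\frac4{N_i}\,\delta_{ij},\qquad N_i>0 .
\end{equation}
With a single form, this only defines $N_1$ and the coupling is arbitrary. Let $N=\sum N_i$. Expanding $|\sum N_ia_i|^2\geq0$, we get
\begin{equation}\label{Nb}
N\leq\frac2\ell+\frac2{p+1}\leq3 .
\end{equation}

The Gregory--Laflamme perturbations preserve the rotations of $S^n$ and the Euclidean motions of the directions $\bar z\in\mathbb R^{p-1}$ of the brane which are orthogonal to the wave vector. We therefore consider the fields
\begin{equation}\label{ansatz}
\mathbf g=e^{-2\Gamma}g+e^{2\rho}g_{S^n}+e^{2\eta}|d\bar z|^2,\qquad \Gamma=n\rho+(p-1)\eta,\qquad F_i=\lambda_i\,\mathrm{vol}_{S^n}.
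\end{equation}
Here $g$ is an arbitrary Lorentzian metric in the remaining three variables, and $\phi=(\rho,\eta,\varphi)$ is an arbitrary function of them. The charges $\lambda_i$ are constant because $dF_i=0$. The field $\eta$ is omitted when $p=1$. By the standard formulas for warped products, the field equations are equivalent to \eqref{ES} with
\begin{gather*}
|\phi|^2=\Gamma^2+n\rho^2+(p-1)\eta^2+\tfrac12|\varphi|^2,\\
V=e^{-2\Gamma}\Big(-\frac{n\ell}2e^{-2\rho}+\frac14\sum_i\lambda_i^2e^{a_i\cdot\varphi-2n\rho}\Big).
\end{gather*}

For $r>r_0>0$ and $\mu_i>0$, set
\[
y=(r_0/r)^\ell,\qquad f=1-y,\qquad H_i=1+\mu_iy,\qquad H=\prod_iH_i^{N_i}.
\]
The non-extremal charged branes \cite{HS,DLP,CT} are
\begin{equation}\label{brane}
\begin{gathered}
\mathbf g=H^{-2\varepsilon\ell}\big(-c^2f\,dt^2+dz^2+e^{2\eta_0}|d\bar z|^2\big)+H^{2\varepsilon(p+1)}\Big(\frac{dr^2}f+r^2g_{S^n}\Big),\\
\varphi=\varphi_0-\frac12\sum_iN_ia_i\log H_i ,
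\end{gathered}
\end{equation}
with charges and surface gravity given by
\begin{equation}\label{charge}
\lambda_i^2e^{a_i\cdot\varphi_0}=N_i\ell^2r_0^{2\ell}\mu_i(1+\mu_i),\qquad
\kappa=\frac{c\,\ell}{2r_0}\prod_i(1+\mu_i)^{-N_i/2}.
\end{equation}
The normalizations can be checked in \eqref{bg} by means of \eqref{rule} and the identities
\[
(fr^n\partial_r)^2\log r=\ell fr^{2\ell},\qquad
(fr^n\partial_r)^2\log H_i=-\ell^2r_0^{2\ell}\mu_i(1+\mu_i)\frac f{H_i^{2}} .
\]
The constants $c$, $\eta_0$ and $\varphi_0$ come from rescalings. The brane under study has $c=1$, $\eta_0=0$ and $\varphi_0=0$. For it,
\[
e^\gamma=r^nH^{1/2},\qquad e^\alpha=f^{1/2}e^\gamma,\qquad dx=r^nHf^{-1/2}dr .
\]
Since $f$ has a simple zero at $r_0$, the radius $r$ is an analytic function of $x^2$ near $0$, and (H1) holds. At infinity $x\sim r^{n+1}/(n+1)$, $\partial_r^j\phi=O(r^{-j})$ for $j\geq1$, and each exponential in $V$ is $O(r^{-2n-2})$. So (H2) holds with $\nu=n/(n+1)$.

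We next compute the specific heat. The temperature is $\kappa/2\pi$, and the entropy per unit volume $\mathcal S$ is a constant multiple of $r_0^n\prod(1+\mu_i)^{N_i/2}$. Let
\begin{equation}\label{Theta}
\Theta=\ell\sum_i\frac{N_i\mu_i}{1+2\mu_i}.
\end{equation}
At fixed charges, \eqref{charge} gives
\[
d\log\kappa=(\Theta-1)\,d\log r_0,\qquad d\log\mathcal S=(n-\Theta)\,d\log r_0 .
\]
By \eqref{Nb}, $\Theta<\ell N/2<n$. The specific heat $\mathcal S(n-\Theta)/(\Theta-1)$ is thus negative exactly when $\Theta<1$.

It remains to find the index of $\mathcal L_0$. We vary the $\dim E$ parameters $(r_0,\eta_0,\varphi_0)$, and determine $\mu_i$ and $c$ from \eqref{charge} with $\lambda_i$ and $\kappa$ fixed. Lemma \ref{family} provides a square matrix $Y(x)$ of solutions of \eqref{jac}. For $x>0$, a variation of the parameters belongs to $\ker Y(x)$ if and only if it can be completed by a variation of $r$ so that the total variation of $(\alpha,\phi)$ vanishes. This variation of $r$ is unique, since $\alpha'>0$.

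Denote total variations by a dot, and put
\[
X=\dot y/y,\qquad Z=\dot r_0/r_0,\qquad h_i=\dot H_i/H_i,\qquad \bar h=\sum_iN_ih_i .
\]
The condition $\dot\eta=0$ only determines $\dot\eta_0$. The conditions $\dot\rho=0$ and $\dot\varphi=0$ are
\begin{equation}\label{c1}
Z=\frac X\ell-\varepsilon(p+1)\bar h,\qquad \dot\varphi_0=\frac12\sum_iN_ia_ih_i .
\end{equation}
We insert these in the variation of the first equation of \eqref{charge}. By \eqref{rule}, the terms containing $\bar h$ cancel, and
\[
2h_i=2X+\frac{1+2\mu_i}{\mu_i(1+\mu_i)}\,\dot\mu_i .
\]
Since $h_i=y(\dot\mu_i+\mu_iX)/H_i$, this equation has the unique solution
\begin{equation}\label{c2}
\dot\mu_i=-\frac{2\mu_i(1+\mu_i)}{K_i}X,\qquad K_i=1+\mu_i(2-y),
\end{equation}
and then $h_i-\dot\mu_i/(1+\mu_i)=(1-K_i^{-1})X$. The whole variation is thus determined by $X$. As $\dot\Gamma=0$ and $\dot\kappa=0$, the last condition $\dot\alpha=0$ reads
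\[
Z+\frac12\sum_i\frac{N_i\dot\mu_i}{1+\mu_i}-\frac{yX}{2(1-y)}-\varepsilon\ell\bar h=0 .
\]
By \eqref{c1}, \eqref{c2} and $\varepsilon(\ell+p+1)=1/2$, it becomes $J(y)X=0$, where
\[
J(y)=\frac2\ell-\sum_iN_i\Big(1-\frac1{K_i}\Big)-\frac y{1-y}.
\]
Hence $\ker Y(x)$ has dimension one if $J(y)=0$, and is trivial otherwise.

For $0\le y<1$ we have $K_i^2\geq(1+\mu_i)^2\geq4\mu_i$. By \eqref{Nb},
\[
J'(y)=\sum_i\frac{N_i\mu_i}{K_i^2}-\frac1{(1-y)^2}\leq\frac N4-1<0 .
\]
In particular $J\not\equiv0$, so the columns of $Y$ are independent. Moreover,
\[
J(0)=\frac2\ell(1-\Theta),\qquad \lim_{y\to1}J(y)=-\infty .
\]
So $J$ has exactly one zero in $(0,1)$ if $\Theta<1$, and none if $\Theta\ge1$. By Lemma \ref{morse}, $L(0)$ has a single negative eigenvalue $-k_0^2$, which is simple, in the first case. It is nonnegative in the second case. Theorem \ref{main} now gives the equivalence conjectured by Gubser and Mitra.

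\begin{theorem}\label{GMthm}
Let $n\ge2$ and $p\geq1$, and assume \eqref{rule}. Consider the linear perturbations of a charged black brane \eqref{brane} within the class \eqref{ansatz}, and let $\Theta$ be given by \eqref{Theta}.
\begin{itemize}
\item[(i)] Suppose that the specific heat at fixed charges is negative, that is, $\Theta<1$. Then there is $k_0>0$ with the following property. For $0<|k|<k_0$ there is exactly one growing mode, up to gauge and a constant factor, and its growth rate is real. For $|k|\geq k_0$ there is none.
\item[(ii)] Suppose that the specific heat is positive or infinite, that is, $\Theta\geq1$. Then there is no growing mode for any $k\neq0$.
\end{itemize}
\end{theorem}

\subsection{D-branes and M-branes}

With a single charge, the condition for instability is
\[
(\ell N-2)\mu<1 .
\]
The parameter $\mu$ is the squared hyperbolic sine of the usual boost parameter, and extremality corresponds to $\mu\to\infty$. Electric branes are brought to the form \eqref{brane} by Hodge duality. In the class \eqref{ansatz}, the self-dual five-form has the stress tensor of a magnetic form without dilaton coupling.

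The black D$p$-branes, $1\le p\le6$, have $N=1$ and $\ell=7-p$. They have a growing mode if and only if $(5-p)\mu<1$. Thus the D5 and D6 branes are unstable at every charge below extremality, while the threshold of the D3 brane is $\mu=1/2$. The M2 and M5 branes have $N=1$, with $\ell=6$ and $\ell=3$. Their thresholds are $\mu=1/4$ and $\mu=1$. The magnetic string of five-dimensional Einstein--Maxwell theory has $N=3$ and $\ell=1$. Its threshold $\mu=1$ agrees with the static analysis of \cite{Miy}.

\subsection{Intersecting branes}

The D1--D5 string in dimension six corresponds to $n=3$, $p=1$, $a_1=-a_2=\sqrt2$ and $N_1=N_2=1$. By Theorem \ref{GMthm}, it has a growing mode if and only if
\[
4\mu_1\mu_2<1 .
\]
The string in dimension five obtained from three intersecting M5 branes has $n=2$, $p=1$ and $N_1=N_2=N_3=1$. It has a growing mode if and only if $\sum_i\mu_i/(1+2\mu_i)<1$.

\begin{remark}
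A zero of $J$ is a radius at which a cavity with prescribed wall temperature, wall geometry and dilatons admits a static linear deformation. For the Schwarzschild solution this is York's radius $r=3r_0/2$ \cite{York}, whose relation to the negative mode was studied in \cite{GR}. The specific heat only gives the sign of $J(0)$. The information particular to the branes \eqref{brane} is that $J$ is monotone.
\end{remark}

\begin{remark}
Part (ii) of Theorem \ref{GMthm} is a statement of mode stability in the class \eqref{ansatz}, where the Gregory--Laflamme instability occurs. We make no claim about perturbations outside this class, or about the nonlinear evolution.
\end{remark}

\end{document}
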